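\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qa}{\widetilde{Q}}
\DeclareMathOperator{\rank}{rank}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Multicolored solution-free sets and minimum cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a system of linear equations whose unknowns are divided into $k$ blocks. A $k$-colored solution-free set is a list of solutions such that no mixture of blocks taken from different members of the list is again a solution. Every cut of the blocks into two groups bounds the size of such a list. We show that for every integer system the minimum cut $h$ gives the correct exponent: the largest list with entries in $[-N,N]$ has size $N^{h-o(1)}$. This extends theorems of Behrend, of Ruzsa and Szemer\'edi, and of Vrana and Christandl. Over $\FF_p^n$ we obtain lists of size $(c_kp)^{hn-o(n)}$. It follows that GHZ states can be distilled stochastically from any $k$-party stabilizer state of local dimension $p$ at a rate within a factor $1-O_k(1/\log p)$ of its minimum cut. For connected code states with one qudit per party we show that the minimum cut is exactly the rate, for every $p$.
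\end{abstract}

\section{Introduction}

Let $k\ge2$, and let $M_1,\dots,M_k$ be matrices with the same number of rows, where $M_i$ has $d_i$ columns. We study the system
\begin{equation}\label{system}
M_1x_1+M_2x_2+\cdots+M_kx_k=0,\qquad x_i\in G^{d_i}.
\end{equation}
Either the matrices are integral and $G=\ZZ$, or they have entries in $\FF_p$ and $G=\FF_p^n$. A \textbf{\emph{solution-free set}} is a list of solutions $x^{1},x^{2},\dots$ such that $(x_1^{j_1},\dots,x_k^{j_k})$ solves \eqref{system} only when $j_1=\cdots=j_k$. In other words, it is an induced matching in the $k$-partite hypergraph of solutions. For the equation $x_1+x_2+x_3=0$ these are the tri-colored sum-free sets. Their growth rate in $\FF_p^n$ was found by Kleinberg, Sawin and Speyer \cite{KSS} together with Pebody \cite{Pebody}, matching the upper bound of \cite{BCCGNSU}.

For $S\subseteq[k]$, let $M_S$ be the matrix formed by the columns of the $M_i$ with $i\in S$. Put
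\[
\lambda(S)=\rank M_S+\rank M_{[k]\setminus S}-\rank M_{[k]},\qquad h=\min_{\emptyset\ne S\subsetneq[k]}\lambda(S).
\]
We call $h$ the \textbf{\emph{minimum cut}} of the system. On solutions, $\sum_{i\in S}M_ix_i$ ranges over a space of dimension $\lambda(S)$. Two members of a solution-free set cannot give it the same value, since they could then be spliced along $S$. This proves the following bound.

\begin{proposition}\label{upper}
A solution-free set has size $O(N^h)$ if its entries are integers in $[-N,N]$, and size at most $p^{hn}$ if $G=\FF_p^n$.
\end{proposition}

The exponent $h$ was known to be right in several cases. For a single equation with nonzero coefficients, $h=1$ and one uses Behrend's construction \cite{Behrend,Ruzsa}. For the system whose solutions are $((a,b),(b,c),(c,a))$, $h=2$ and the lower bound is that of Ruzsa and Szemer\'edi \cite{RS}. Strassen \cite{Strassen87} proved its algebraic counterpart for the matrix multiplication tensor, and later handled all tight tensors of order three \cite{Strassen91}.

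For $k\ge4$ no general formula has been available. Vrana and Christandl \cite{VC} proved the min-cut formula, for tensors, when every equation asserts that two unknowns are equal. Their proof uses the orthogonal representations of Lov\'asz, Saks and Schrijver \cite{LSS}, and so depends on there being an underlying graph. Lov\'asz and Sauermann \cite{LS} treated $x_1+\cdots+x_k=0$ in $\FF_p^n$. Christandl, Vrana and Zuiddam \cite{CVZ} gave a general lower bound by hashing. Arunachalam, Vrana and Zuiddam \cite[Problem 1.1]{AVZ} pose the problem of determining induced matching rates in higher order, and point out that this bound is not known to be tight. We determine the exponent for all linear systems.

\begin{theorem}\label{integers}
Fix an integer system \eqref{system} with minimum cut $h$. For large $N$ it has a solution-free set with entries in $[-N,N]$ and size at least $N^he^{-O((\log N)^{2/3})}$.
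\end{theorem}

\begin{theorem}\label{fields}
Fix a prime $p$ and a system \eqref{system} over $\FF_p$ with minimum cut $h$. For large $n$ it has a solution-free set over $\FF_p^n$ of size at least $(k^{-k^2}p)^{hn}e^{-O(\sqrt n\log n)}$.
\end{theorem}

For example, let $x_i=(f(i),f'(i))$, where $f$ ranges over the polynomials of degree less than $D$ and $2\le D\le 2k-2$. Then $h=2$, so the largest solution-free sets have size $N^{2-o(1)}$. The constant $k^{-k^2}$ in Theorem \ref{fields} is crude, but by \cite{BCCGNSU} it cannot be replaced by $1$.

Solution-free sets give lower bounds on the subrank of tensors. The subrank $Q(T)$ of a $k$-tensor $T$ is the size of the largest diagonal tensor obtainable from $T$ by applying a linear map to each factor. The asymptotic subrank is $\Qa(T)=\lim Q(T^{\otimes n})^{1/n}$. If $T$ is a quantum state, then $\log_p\Qa(T)$ is the optimal rate at which $p$-level GHZ states can be distilled from it by stochastic local operations and classical communication. No flattening of $T$ to a matrix has rank below $\Qa(T)$. The theorem of \cite{VC} says that this bound is attained by products of GHZ states shared among subsets of the parties. These are very special stabilizer states, and in large dimension we obtain nearly the same conclusion for all stabilizer states.

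\begin{theorem}\label{stabilizer}
Let $T$ be a stabilizer state on qudits of prime dimension $p$, divided in any way among $k$ parties. Let $p^h$ be the least rank of a flattening of $T$. Then
\[
h\Bigl(1-\frac{k^2\log k}{\log p}\Bigr)\le\log_p\Qa(T)\le h .
\]
\end{theorem}

For one class of states we can remove the error term, even for qubits.

\begin{theorem}\label{codes}
Suppose that \eqref{system} is a system over $\FF_p$ with $d_1=\cdots=d_k=1$ and $h=1$. Let $T=\sum_x e_{x_1}\otimes\cdots\otimes e_{x_k}\in(\CC^p)^{\otimes k}$, where the sum is over all solutions in $\FF_p^k$. Then $\Qa(T)=p$.
\end{theorem}

After local Fourier transforms, this covers the graph state of every connected bipartite graph with one qudit per party, and in particular the cluster states.

The idea we take from \cite{KSS}, which goes back to Coppersmith and Winograd \cite{CW}, is to keep a vertex only if a linear image of it lies in a set of Behrend type. A linear relation among the images can then hold only in the intended way. We apply many such tests in succession, each relying on what the earlier ones have established. A splitting-off lemma tells us the order in which to apply them.

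Several ingredients have precedents. Splitting off is due to Lov\'asz for graphs \cite{Lovasz}, and the inequality behind our version is a form of the Bixby--Coullard inequality for matroids \cite[Chapter 8]{Oxley}. The sphere and tangent hyperplanes of Lemma \ref{sphere} appear in constructions of skew corner-free sets \cite{Beker}, and a quadratic test of a guessed label is also used in \cite{OpenAI}. Writing codewords along diagonals is a device from streaming codes \cite{MS}. The passage from the additive to the multiplicative group of a finite field, which we use for Theorem \ref{codes}, was used for matrix rigidity in \cite{DL}.

\section{Notation}

We write $[k]=\{1,\dots,k\}$. Logarithms are natural. Implied constants may depend on the system, and on $p$ when the system is defined over $\FF_p$. All of our theorems are trivial when $h=0$, so we assume $h\ge1$.

Let the system be defined over a field $\FF$. Let $V$ be its space of solutions over $\FF$, let $D=\dim V$, and let $U$ be the dual space of $V$. Elements of $U$ are called \textbf{\emph{forms}}. Let $A_i\subseteq U$ be the space of forms that depend only on $x_i$, and put $A_S=\sum_{i\in S}A_i$. Thus $A_{[k]}=U$. If $G$ is a vector space over $\FF$, a form $u$ can be evaluated at a solution $x$ over $G$, giving $u(x)\in G$. The values of a basis of $U$ are free coordinates on the set of such solutions.

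The map $x\mapsto\sum_{i\in S}M_ix_i$ on $V$ has rank $\lambda(S)$. Its kernel is spanned by the solutions supported on $S$ and the solutions supported on $[k]\setminus S$. Taking annihilators gives
\begin{equation}\label{cut}
\lambda(S)=\dim\bigl(A_S\cap A_{[k]\setminus S}\bigr)=\dim A_S+\dim A_{[k]\setminus S}-\dim U .
\end{equation}
We use \eqref{cut} to define $\lambda$ and the minimum cut for any list of subspaces spanning a vector space. Note that $\dim A_i\ge h$ for every $i$.

In Sections 3 and 4, $\FF$ is a finite field of characteristic $p$ with $|\FF|\ge\max(D,2^k)$.

\section{Connectivity}

Our first lemma removes one subspace from the list without lowering the minimum cut.

\begin{lemma}\label{split}
Let $3\le j\le k$. Let $A_1,\dots,A_j$ be subspaces of a vector space $W$ over $\FF$, with $A_1+\cdots+A_{j-1}=W$ and with minimum cut at least $h$. Then there is a subspace $L\subseteq A_j$ with $\dim L\le h$ such that the images of $A_1,\dots,A_{j-1}$ in $W/L$ have minimum cut at least $h$.
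\end{lemma}

\begin{proof}
Write $r(X)=\dim A_X$ and $w=\dim W$. For a nonempty proper subset $S$ of $[j-1]$, put $S'=[j-1]\setminus S$ and
\[
\mu^-(S)=r(S)+r(S')-w,\qquad \mu^+(S)=r(S\cup\{j\})+r(S'\cup\{j\})-w .
\]
We claim that for any two such sets $S$ and $T$,
\begin{equation}\label{uncross}
\mu^-(S)+\mu^+(T)\ge2h .
\end{equation}
If $S\cap T$ or $S'\cap T'$ is empty, then $S\cap T'$ and $S'\cap T$ are both nonempty. Since $\mu^+(T)=\mu^+(T')$, we may therefore assume that $S\cap T$ and $S'\cap T'$ are nonempty. By submodularity,
\begin{align*}
r(S)+r(T\cup\{j\})&\ge r(S\cap T)+r(S\cup T\cup\{j\}),\\
r(S')+r(T'\cup\{j\})&\ge r(S'\cap T')+r(S'\cup T'\cup\{j\}).
\end{align*}
Adding these and subtracting $2w$ gives $\mu^-(S)+\mu^+(T)\ge\lambda(S\cap T)+\lambda(S'\cap T')$, which proves \eqref{uncross}.

Let $t=\max\{0,\,h-\min_S\mu^-(S)\}$, so that $t\le h\le\dim A_j$. Choose a basis for a $t$-dimensional space $L\subseteq A_j$ one vector at a time. At each step, avoid $A_X+L_0$ for every $X\subseteq[j-1]$ with $A_j\not\subseteq A_X+L_0$, where $L_0$ is the span of the vectors chosen so far. This is possible because $A_j$ is not a union of fewer than $|\FF|$ proper subspaces. Then
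\[
\dim(A_X+L)=\min\{r(X)+t,\ r(X\cup\{j\})\}\qquad\text{for all }X\subseteq[j-1].
\]
So the value of the cut $S$ in $W/L$ is
\[
\dim(A_S+L)+\dim(A_{S'}+L)-w-t=\min\{\mu^-(S)+t,\ \lambda(S),\ \lambda(S'),\ \mu^+(S)-t\}.
\]
The first three terms are at least $h$. The fourth is at least $h$ by \eqref{uncross} if $t>0$, and because $\mu^+(S)\ge\lambda(S)$ if $t=0$.
\end{proof}

We return to the subspaces $A_1,\dots,A_k$ of $U$. Given an ordered basis $u_1,\dots,u_D$ of $U$, let $E_a$ be the span of $u_1,\dots,u_a$, and define
\[
I_i=\{a:\ u_a\in A_i+E_{a-1}\},\qquad R_a=\{i:\ I_i\text{ has at least $h$ elements greater than }a\}.
\]
The number of elements of $I_i$ greater than $a$ is the dimension of the image of $A_i$ in $U/E_a$. In particular $|I_i|=\dim A_i\ge h$. Call an index $a\le D-h$ \textbf{\emph{exceptional}} if there is no $i\in R_a$ with $u_a\in A_i$.

\begin{lemma}\label{basis}
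The basis can be chosen so that:
\begin{enumerate}
\item every $u_a$ lies in one of the spaces $A_i$;
\item there are at most $(k-2)h$ exceptional indices;
\item if $a$ is exceptional, then $u_a\in E_{a-1}+A_{R_a}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We append vectors in stages $j=k,k-1,\dots,1$. Bars denote images in the quotient of $U$ by the vectors chosen so far. At the start of stage $j\ge2$, the spaces $\bar A_1,\dots,\bar A_j$ will span this quotient and have minimum cut at least $h$. This holds for $j=k$.

In stage $j\ge2$, let $Z=\bar A_j\cap\bar A_{[j-1]}$, so that $\dim Z\ge h$. First append vectors of $A_j$ whose images are a basis for a complement of $Z$ in $\bar A_j$. The new quotient is naturally $\bar A_{[j-1]}$, and $\bar A_j$ becomes $Z$. No cut has changed, because
\[
\bar A_S\cap(\bar A_{[j-1]\setminus S}+\bar A_j)=\bar A_S\cap(\bar A_{[j-1]\setminus S}+Z)\qquad\text{for }S\subseteq[j-1].
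\]
The image of $A_j$ still has dimension at least $h$. So $j\in R_a$ for each index $a$ just added, and none of these indices is exceptional.

If $j\ge3$, next append at most $h$ vectors of $A_j$ whose images are a basis for the space $L$ of Lemma \ref{split}. This restores our hypothesis for stage $j-1$. In particular $\bar A_1,\dots,\bar A_{j-1}$ still have dimension at least $h$. So for each index $a$ added in this step we have $[j-1]\subseteq R_a$, and also $u_a\in E_{a-1}+A_{[j-1]}$.

After stage $2$ the quotient equals $\bar A_1$ and has dimension at least $h$. In stage $1$, complete the basis with vectors of $A_1$. If $a\le D-h$ is added in this stage, then $A_1$ maps onto $U/E_a$, so $1\in R_a$ and $a$ is not exceptional. Thus exceptional indices arise only in the $k-2$ applications of Lemma \ref{split}.
\end{proof}

\section{The construction}

Let $G$ be a finite vector space over $\FF$ with $|G|=p^\nu$. As a group we identify it with $\FF_p^\nu$. For $z=(z_1,\dots,z_t)\in G^t$, write $\Sigma z=z_1+\cdots+z_t$. The next lemma supplies our sets of Behrend type. Unlike a progression-free set, they force only a sum to take its intended value, and they leave the summands free.

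\begin{lemma}\label{sphere}
For each $t\ge1$ there is a set $B\subseteq G^t$ of density at least $(t^\nu\nu p^2)^{-t}$ with the following property. If $z^0,z^1,\dots,z^t\in B$ satisfy
\[
\Sigma z^1=\cdots=\Sigma z^t\qquad\text{and}\qquad z^1_1+z^2_2+\cdots+z^t_t=\Sigma z^0,
\]
then $\Sigma z^0=\Sigma z^1$. Every translate of $B$ has the same property.
\end{lemma}

\begin{proof}
Consider the tuples $z$ of $t$ vectors in $\ZZ^\nu$ with all coordinates in $[0,p/t)$. There are at least $(p/t)^{\nu t}$ of them. Each of the $t$ inner products $\langle z_i,\Sigma z\rangle$ takes at most $\nu p^2$ values. Let $(\beta_1,\dots,\beta_t)$ be the most common list of values, and let $B$ be the reduction modulo $p$ of the tuples attaining it. This set has the stated density. With $\beta=\sum\beta_i$, each of these tuples satisfies $\|\Sigma z\|^2=\beta$.

A sum of $t$ of our vectors has its coordinates in $[0,p)$, so the hypotheses hold in $\ZZ^\nu$ as well. Put $y=\Sigma z^0$ and $v=\Sigma z^1$. Then
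\[
\langle y,v\rangle=\sum_{i=1}^t\langle z_i^i,\Sigma z^i\rangle=\beta=\|y\|^2=\|v\|^2,
\]
so $y=v$. Finally, translating $B$ by $w$ adds $\Sigma w$ to both sides of every equation in the statement.
\end{proof}

Fix a basis as in Lemma \ref{basis}, distinct elements $\alpha_1,\dots,\alpha_D\in\FF$, and an integer $m\ge1$. A solution $x$ over $G^{m+D-1}$ is a sequence of solutions $x[1],\dots,x[m+D-1]$ over $G$. We use as its coordinates the \textbf{\emph{symbols}}
\[
y_x(a,\sigma)=u_a\bigl(x[\sigma+D-a]\bigr),\qquad a\in[D],\quad 1\le\sigma+D-a\le m+D-1 .
\]
The symbols with a given $\sigma$ form \textbf{\emph{diagonal}} $\sigma$. Diagonals $1,\dots,m$ contain a symbol for every $a$. The purpose of the shift is that, for $b<a$,
\begin{equation}\label{earlier}
u_b\bigl(x[\sigma+D-a]\bigr)=y_x\bigl(b,\sigma-(a-b)\bigr)
\end{equation}
belongs to an earlier diagonal.

A \textbf{\emph{message}} is a sequence $s=(s_1,\dots,s_m)$ of polynomials of degree less than $h$ with coefficients in $G$. There are $|G|^{hm}$ messages. Let $x(s)$ be the solution whose symbols are
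\[
y_{x(s)}(a,\sigma)=\begin{cases}s_\sigma(\alpha_a)&\text{if }1\le\sigma\le m,\\0&\text{otherwise.}\end{cases}
\]

For each exceptional $a$, use Lemma \ref{basis} to write
\[
u_a=e_a+\sum_{i\in R_a}g_{a,i},\qquad e_a\in E_{a-1},\quad g_{a,i}\in A_i .
\]
The set $R_a$ is nonempty because $u_a\notin E_{a-1}$. Fix $i_a\in R_a$. For $\sigma\in[m]$ and a message $s$, put $\tau=\sigma+D-a$ and define the hash $z_{a,\sigma}(s)\in G^{R_a}$ by
\[
z_{a,\sigma}(s)_i=\begin{cases}g_{a,i}\bigl(x(s)[\tau]\bigr)&\text{if }i\ne i_a,\\ (g_{a,i}+e_a)\bigl(x(s)[\tau]\bigr)&\text{if }i=i_a.\end{cases}
\]
Then $\Sigma z_{a,\sigma}(s)=s_\sigma(\alpha_a)$. Let $B_{a,\sigma}\subseteq G^{R_a}$ be a uniformly random translate of the set in Lemma \ref{sphere}, chosen independently for each pair $(a,\sigma)$. Define
\[
\Omega=\{s:\ z_{a,\sigma}(s)\in B_{a,\sigma}\text{ for all exceptional $a$ and all }\sigma\in[m]\}.
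\]

\begin{lemma}\label{free}
Whatever the translates, the solutions $x(s)$ with $s\in\Omega$ form a solution-free set.
\end{lemma}

\begin{proof}
Let $s^1,\dots,s^k\in\Omega$, and suppose that $x=(x(s^1)_1,\dots,x(s^k)_k)$ is a solution. We show by induction on $\sigma$ that diagonal $\sigma$ of $x$ equals diagonal $\sigma$ of $x(s^i)$ for every $i$. It will follow that $s^1=\cdots=s^k$.

Assume this for all earlier diagonals, and let $\tau=\sigma+D-a$. Forms in $A_i$ agree on $x[\tau]$ and $x(s^i)[\tau]$, because these solutions have the same $i$th block. Forms in $E_{a-1}$ agree on them by \eqref{earlier} and the inductive hypothesis. Hence
\begin{equation}\label{known}
y_x(a,\sigma)=y_{x(s^i)}(a,\sigma)\qquad\text{whenever }a\in I_i .
\end{equation}
Every $a$ lies in some $I_i$. So if $\sigma\notin[m]$, then diagonal $\sigma$ of $x$ is zero, as required.

Now let $\sigma\in[m]$. Let $f$ be the polynomial of degree less than $h$ with $f(\alpha_a)=y_x(a,\sigma)$ for the $h$ indices $a>D-h$. We prove this equality for the remaining $a$ by downward induction. Let $a\le D-h$, and suppose that it holds for all larger indices. If $i\in R_a$, then by \eqref{known} the polynomials $s^i_\sigma$ and $f$ agree at $h$ points. So
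\begin{equation}\label{decoded}
s^i_\sigma=f\qquad\text{for all }i\in R_a .
\end{equation}
If $a$ is not exceptional, then $a\in I_i$ for some $i\in R_a$, and \eqref{known} and \eqref{decoded} give $y_x(a,\sigma)=f(\alpha_a)$.

Suppose that $a$ is exceptional, and choose $j$ with $u_a\in A_j$. Put $z^0=z_{a,\sigma}(s^j)$, and put $z^i=z_{a,\sigma}(s^i)$ for $i\in R_a$. All of these lie in $B_{a,\sigma}$. By \eqref{decoded}, $\Sigma z^i=f(\alpha_a)$ for every $i\in R_a$. By \eqref{known}, $\Sigma z^0=y_x(a,\sigma)$. The form $g_{a,i}$ agrees on $x[\tau]$ and $x(s^i)[\tau]$, and $e_a$ agrees on $x[\tau]$ and $x(s^{i_a})[\tau]$. Therefore
\[
\sum_{i\in R_a}z^i_i=e_a(x[\tau])+\sum_{i\in R_a}g_{a,i}(x[\tau])=u_a(x[\tau])=\Sigma z^0 .
\]
Lemma \ref{sphere} now gives $y_x(a,\sigma)=\Sigma z^0=f(\alpha_a)$. This completes the downward induction.

Finally, $|I_i|\ge h$ for every $i\in[k]$, so \eqref{known} shows that $s^i_\sigma=f$ for every $i$. This completes the induction on $\sigma$.
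\end{proof}

\begin{lemma}\label{count}
There is a solution-free set over $\FF_p^{\nu(m+D-1)}$ of size at least
\[
p^{h\nu m}\,(k^\nu\nu p^2)^{-k^2hm}.
\]
\end{lemma}

\begin{proof}
A fixed message must pass at most $(k-2)hm$ independent tests. Since $|R_a|\le k$, it passes each with probability at least $(k^\nu\nu p^2)^{-k}$. So the expected size of $\Omega$ is at least the stated quantity. Fix translates attaining this expectation and apply Lemma \ref{free}.
\end{proof}

It remains to choose the parameters.

\begin{proof}[Proof of Theorem \ref{fields}]
Let $\FF$ be a fixed extension of $\FF_p$ of size at least $\max(D,2^k)$. Extending scalars changes neither the ranks nor the set of solutions over an $\FF$-vector space. Let $\nu=\sqrt n+O(1)$ be a multiple of $[\FF:\FF_p]$, and let $m=\lfloor n/\nu\rfloor-D+1$. Apply Lemma \ref{count} and pad with zero coordinates. Since $\nu m=n-O(\sqrt n)$, the resulting set has size at least
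\[
(k^{-k^2}p)^{h\nu m}(\nu p^2)^{-k^2hm}\ge(k^{-k^2}p)^{hn}e^{-O(\sqrt n\log n)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{integers}]
Let $K\ge1$ be the sum of the absolute values of all entries of the matrices, and let $\rho$ be their number of rows. Put $\nu=m=\lceil(\log N)^{1/3}\rceil$ and $n=\nu(m+D-1)$. By Bertrand's postulate there is a prime $p$ with
\[
N^{1/n}/(4K)\le p\le N^{1/n}/(2K).
\]
Then $\log p=\Theta((\log N)^{1/3})$. For large $N$, reduction modulo $p$ preserves the rank of every $M_S$, and we may take $\FF=\FF_p$. Lemma \ref{count} gives a solution-free set over $\FF_p^n$ of size at least
\[
p^{hn}\,p^{-h\nu(D-1)}(k^\nu\nu p^2)^{-k^2hm}\ge N^he^{-O((\log N)^{2/3})}.
\]

Lift all coordinates to $\{0,\dots,p-1\}$. On each lifted member, the left side of \eqref{system} equals $p$ times a vector of $\rho n$ integers in $[-K,K]$. Keep the members for which this vector takes its most common value. This loses a factor of at most $(2K+1)^{\rho n}=e^{O((\log N)^{2/3})}$. Subtract one fixed remaining member from all of them. We now have solutions over $\ZZ^n$ with coordinates in $(-p,p)$. They form a solution-free set, because any mixed solution reduces modulo $p$ to a mixed solution for the original set.

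Finally, map $\ZZ^n$ to $\ZZ$ by $(c_0,\dots,c_{n-1})\mapsto\sum c_\ell b^\ell$, where $b=2Kp$. The resulting entries have absolute value at most $b^n\le N$. For any mixture of our solutions, every coordinate of the left side of \eqref{system} has absolute value less than $b$. So the left side maps to zero only if it is zero, and the image is again solution-free.
\end{proof}

\section{Tensors}

To a system over $\FF_p$ we attach the tensor $\sum_xe_{x_1}\otimes\cdots\otimes e_{x_k}$, summed over its solutions. The $n$th power of this tensor is the same sum over the solutions in $\FF_p^n$. Deleting all basis vectors except those used by a solution-free set leaves a diagonal tensor. So Theorem \ref{fields} bounds the subrank from below.

\begin{proof}[Proof of Theorem \ref{stabilizer}]
The upper bound is the flattening bound. By \cite{Schlingemann}, invertible maps on the individual qudits take $T$ to a graph state
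\[
\sum_x\omega^{\sum_{u<v}\Gamma_{uv}x_ux_v}\bigotimes_ve_{x_v},\qquad\omega=e^{2\pi i/p},
\]
where $\Gamma$ is a symmetric matrix over $\FF_p$ with zero diagonal, indexed by the qudits. For a set $S$ of parties, let $\gamma(S)$ be the rank of the submatrix of $\Gamma$ with rows held by $S$ and columns held by the other parties. The flattening along $S$ has rank $p^{\gamma(S)}$, so $h=\min_S\gamma(S)$.

In $T^{\otimes n}$ each $x_v$ lies in $\FF_p^n$, and the product $x_ux_v$ becomes the dot product. Put $n'=\lfloor n/2\rfloor-1$. There is a subspace of $\FF_p^n$ with coordinates $(y,z)\in\FF_p^{n'}\times\FF_p^{n'}$ in which the dot product is $y\cdot z'+z\cdot y'$. For odd $p$ this holds because a nondegenerate form in $n$ variables has Witt index at least $n'$. For $p=2$, the vectors of even weight on an odd number of coordinates carry a nondegenerate alternating form, and we use a symplectic basis.

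Restrict every $x_v$ to this subspace. The exponent of $\omega$ becomes $\sum_vz_v\cdot(\Gamma y)_v$. A Fourier transform in each $z_v$ then gives the $n'$th power of the tensor of the system $w=\Gamma y$, in which the party holding $v$ holds $(y_v,w_v)$. For this system, $\dim A_S$ is the number of qudits held by $S$ plus $\gamma(S)$. By \eqref{cut}, $\lambda(S)=2\gamma(S)$, so the minimum cut is $2h$. Theorem \ref{fields} gives $Q(T^{\otimes n})\ge(k^{-k^2}p)^{2hn'}e^{-o(n)}$, which is the claimed bound.
\end{proof}

For the rest of this section, take a system as in Theorem \ref{codes} and let $q=p^n$. Identifying $\FF_p^n$ with $\FF_q$ reveals a large cyclic symmetry of $T^{\otimes n}$, namely multiplication by scalars. We will hash by the characters of this cyclic group.

Let $X$ be the complement of the hyperplanes $x_i=0$ in the projective space of $V$. No coordinate vanishes identically on $V$, because $h=1$. So $X$ is smooth and affine of dimension $D-1$, and $|X(\FF_q)|=(1+O(1/q))q^{D-1}$. Let $H$ be the group of tuples $\chi=(\chi_1,\dots,\chi_k)$ of complex characters of $\FF_q^\times$ with $\prod\chi_i=1$. For $\chi\in H$ put
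\[
J(\chi)=\sum_{x\in X(\FF_q)}\prod_{i=1}^k\chi_i(x_i).
\]
For $\emptyset\ne S\subsetneq[k]$, let $H_S$ be the subgroup of $H$ defined by $\prod_{i\in S}\chi_i=1$. Call $\chi$ \textbf{\emph{generic}} if it lies in no $H_S$. We need the following standard consequence of Deligne's work; see \cite{Loeser} for a study of these sums.

\begin{lemma}\label{deligne}
If $\chi$ is generic, then $|J(\chi)|=O(q^{(D-1)/2})$.
\end{lemma}

\begin{proof}
The sum $J(\chi)$ is the sum of the Frobenius traces of a tame Kummer sheaf $\mathcal L$ of rank one on $X$. Blow up the nonempty intersections of the hyperplanes in order of increasing dimension. This gives a smooth compactification of $X$ whose boundary has normal crossings \cite{DP}. Along the boundary component belonging to an intersection, the monodromy of $\mathcal L$ is $\prod_{i\in S}\chi_i$, where $S$ is the set of coordinates vanishing on that intersection. The set $S$ is nonempty and proper, so this monodromy is nontrivial.

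It follows that $H_c^*(X_{\overline\FF_q},\mathcal L)=H^*(X_{\overline\FF_q},\mathcal L)$. Since $X$ is smooth and affine, this cohomology is concentrated in degree $D-1$ \cite[Sommes trig., 1.19--1.20]{SGA}. By tameness, its dimension is the absolute value of the Euler characteristic of $X$ \cite{Illusie}, which does not depend on $q$ or $\chi$. The Frobenius eigenvalues have absolute value at most $q^{(D-1)/2}$ \cite{WeilII}, and the trace formula gives the bound.
\end{proof}

\begin{lemma}\label{nonzero}
There is a constant $c>0$ such that, for large $q$, we have $J(\chi)\ne0$ for at least $c|H|$ elements $\chi\in H$.
\end{lemma}

\begin{proof}
The group $H$ is dual to $(\FF_q^\times)^k$ modulo scalars, so Parseval's identity gives
\[
\sum_{\chi\in H}|J(\chi)|^2=|H|\,|X(\FF_q)|.
\]
The subgroup $H_S$ has index $q-1$. By orthogonality, $\sum_{\chi\in H_S}|J(\chi)|^2$ is $|H_S|$ times the number of pairs $(x,\xi)\in X(\FF_q)\times\FF_q^\times$ such that multiplying the coordinates of $x$ in $S$ by $\xi$ gives another solution. If $\xi\ne1$, this forces $\sum_{i\in S}M_ix_i=0$, a condition of codimension $\lambda(S)\ge1$. So there are $O(q^{D-1})$ such pairs in all.

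The nongeneric characters therefore contribute $O(|H|q^{D-2})$ to Parseval's sum, and the generic ones contribute $(1-O(1/q))|H|q^{D-1}$. By Lemma \ref{deligne}, each generic character contributes $O(q^{D-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{codes}]
Clearly $\Qa(T)\le p$. In each factor of $T^{\otimes n}$, delete the basis vector indexed by $0\in\FF_q$ and apply the Fourier transform of $\FF_q^\times$. The entry of the new tensor at $(\chi_1,\dots,\chi_k)$ is $(q-1)J(\chi)$ if $\chi\in H$, and zero otherwise.

Identify the character group of $\FF_q^\times$ with $\ZZ/(q-1)$. By Behrend's construction \cite{Behrend,Ruzsa}, there is a set $P$ of $q^{1-o(1)}$ integers in $[0,(q-1)/k]$ in which $b_1+\cdots+b_{k-1}=(k-1)b_k$ holds only when all the $b_i$ are equal. The same is then true modulo $q-1$. Choose $\chi^0\in H$ uniformly at random, and for $b\in P$ put
\[
\chi^b=\chi^0+(b,\dots,b,-(k-1)b)\in H .
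\]
A mixture of these tuples lies in $H$ only if all of its coordinates come from the same $b$. Each $\chi^b$ is uniform in $H$. So by Lemma \ref{nonzero}, for some $\chi^0$ at least $c|P|$ of them have $J(\chi^b)\ne0$. Keeping only the basis vectors used by these tuples leaves a diagonal tensor with nonzero diagonal entries. Hence $Q(T^{\otimes n})\ge p^{n-o(n)}$.
\end{proof}

\begin{remark}
The change of basis in this proof cannot be avoided. The four-qubit cluster state corresponds to the system $x_1=x_2=x_3+x_4$ over $\FF_2$. Its solution-free sets are tri-colored sum-free sets, so they have size $O(1.89^n)$ by \cite{BCCGNSU}, while its asymptotic subrank over $\CC$ is $2$.
\end{remark}

Two questions remain open. We have not shown that $\Qa(T)=p^h$ for every stabilizer state when $p$ is fixed: Theorem \ref{stabilizer} is sharp only as $p\to\infty$, and scalar multiplication provides only one of the $h$ units that would be needed. We also do not know whether the error term in Theorem \ref{integers} can be improved to Behrend's $e^{-O(\sqrt{\log N})}$ for every system.

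\end{document}
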